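\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem*{con}{Conventions}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\hgt}{ht}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\KK{\mathbb{K}}
\newcommand\DD{\mathbb{D}}
\newcommand\PP{\mathbb{P}}
\newcommand\Aff{\mathbb{A}}
\newcommand\Qbar{\overline{\mathbb{Q}}}

\title{Runge's theorem in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11G35 (11J68, 12E25, 14G05)}
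\keywords{Integral points, Hilbert's irreducibility theorem, Runge's method, Lang--Vojta conjecture, product theorem}

\begin{document}

\begin{abstract}
The Lang--Vojta conjecture predicts that the integer points of affine space which lift to a sufficiently ramified cover lie on a hypersurface. We prove this, in every dimension, for covers of large degree which split completely over the single point $(\infty,\ldots,\infty)$. For covers of the plane degree three suffices, and this is optimal. The proof combines a Thue--Siegel argument with Faltings's product theorem.
\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}

Let $F(x_1,\ldots,x_m,z)$ be an irreducible polynomial with integer coefficients. By Hilbert's irreducibility theorem, the polynomial $F(x,z)$ stays irreducible for most $x$ in $\ZZ^m$. We are interested in the much stronger statement that the exceptions are not Zariski dense.

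If $m=1$, this asks for finiteness, and there is a classical criterion which only involves the fibre at infinity. Runge \cite{Runge} proved that an affine curve has finitely many integer points if its points at infinity are not all conjugate over $\QQ$. Sprind\v{z}uk \cite{Sprindzuk} refined this to a statement about the factorization of $F(x,z)$; see also \cite{BombieriWeil, Debes}. In particular, if the fibre at infinity splits completely, then the Galois group of $F(x,z)$ equals the generic one for all but finitely many integers $x$.

In this paper we extend this criterion to any number of variables. Our hypothesis still concerns just one fibre, namely the fibre over the point $(\infty,\ldots,\infty)$ of $(\PP^1)^m$.

\begin{definition}
Let $F\in\ZZ[x_1,\ldots,x_m,z]$ have degree $d_i$ in $x_i$ and degree $n\geq 1$ in $z$. The \emph{corner polynomial} $F_\infty\in\ZZ[z]$ is the coefficient of $x_1^{d_1}\cdots x_m^{d_m}$ in $F$. We say that $F$ is \emph{unramified at the corner} if $F_\infty$ has $n$ distinct roots, and \emph{split at the corner} if $F_\infty$ has $n$ distinct rational roots.
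\end{definition}

We write $\Gamma$ for the Galois group of $F$ over $\QQ(x_1,\ldots,x_m)$ and, for $x$ in $\ZZ^m$, we write $\Gamma_x$ for the Galois group of $F(x,z)$ over $\QQ$. We begin with two variables.

\begin{theorem}\label{thm:plane}
Let $F\in\ZZ[x_1,x_2,z]$ be irreducible and split at the corner. Then $\Gamma_x$ has index at most two in $\Gamma$ for all $x$ in $\ZZ^2$ outside finitely many algebraic curves. In particular, if $n\geq 3$, the points $x$ in $\ZZ^2$ for which $F(x,z)$ has a rational root are not Zariski dense.
\end{theorem}

For example, the theorem applies to every irreducible polynomial of multidegree $(d_1,d_2,3)$ with corner polynomial $z^3-z$, whatever its other coefficients are. Index two does occur on a dense set (Remark \ref{rem:sharp}).

To state the general result, assume only that $F$ is unramified at the corner, and let $\Gamma_\infty$ be the Galois group of $F_\infty$. If all the $|x_i|$ are large, each root of $F(x,z)$ is close to exactly one root of $F_\infty$. Matching the roots in this way, we view $\Gamma_\infty$ and $\Gamma_x$ as subgroups of $\Gamma$, and we may form the product set $\Gamma_\infty\Gamma_x$. Define
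\[
C_1=1,\qquad C_2=2,\qquad C_m=m^{m^2}\quad (m\geq 3).
\]

\begin{theorem}\label{thm:main}
Let $F\in\ZZ[x_1,\ldots,x_m,z]$ be unramified at the corner. Then there is a hypersurface $Z\subset \Aff^m$ such that, for every $x$ in $\ZZ^m\setminus Z$,
\[
|\Gamma_\infty\Gamma_x|\geq |\Gamma|/C_m .
\]
\end{theorem}

Note that the constant depends only on the number of variables. For $m=1$ we recover the equality $\Gamma_\infty\Gamma_x=\Gamma$ which follows from Sprind\v{z}uk's work. In terms of factorization, we obtain the following.

\begin{corollary}\label{cor:factors}
Let $F$ be irreducible and unramified at the corner, and let $\delta$ be the largest degree of an irreducible factor of $F_\infty$ over $\QQ$. Then the following statements hold for all $x$ in $\ZZ^m$ outside a hypersurface.
\begin{enumerate}
\item Every irreducible factor of $F(x,z)$ over $\QQ$ has degree at least $n/(C_m\delta)$.
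\item If $\delta=1$, $n>C_m$, and $\Gamma$ contains the alternating group $A_n$, then $F(x,z)$ is irreducible.
\end{enumerate}
\end{corollary}

In the situation of $(2)$, the number of exceptions to Hilbert's theorem with $|x_i|\leq B$ is therefore $O(B^{m-1})$. The large sieve gives $O(B^{m-1/2}\log B)$; see \cite[Chapter~13]{Serre}, and see \cite{BPW} for recent progress on such counts. These counting methods do not confine the exceptions to a hypersurface.

Let us explain where the difficulty lies. If the numbers $\log|x_i|$ are all comparable, then Runge's construction of an auxiliary function goes through. Suppose instead that $\log|x_2|$ is much larger than $\log|x_1|$. It is then natural to fix $x_1$. However, the fibre over $(x_1,\infty)$ is usually irreducible, so that the resulting curve no longer satisfies Runge's condition. Siegel's theorem typically leaves finitely many $x_2$ for each $x_1$, which says nothing about Zariski density. What we face is an approximation problem whose target moves with $x_1$ and lies in a number field which also moves with $x_1$.

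We use that this number field itself comes from a point which is very close to a fixed fibre. More precisely, we travel from the corner to $x$ in steps, changing at each step a block of coordinates of comparable logarithmic size. Each step provides a good approximation, and the Galois actions at consecutive steps are linked. We then construct one auxiliary polynomial for all steps together.

This is a version of the Thue--Siegel principle of Bombieri \cite{BombieriThue}, in which one excellent approximation controls all much larger ones; for the use of Galois symmetry in this principle, see \cite{BPV}. Our zero estimate is Faltings's product theorem \cite{Faltings}, used as in Faltings--W\"ustholz \cite{FW}, and the idea of treating slowly growing numbers as constants comes from the theory of moving targets \cite{VojtaMoving}. The closest earlier results we know of concern special covers. Chudnovsky \cite{Chudnovsky} studied approximations to values of algebraic functions of one variable, and Amoroso--Masser--Zannier \cite{AMZ1, AMZ2} studied one-parameter families of norm form equations. For the cover defined by Diophantine quadruples, a polynomial bound for the largest variable in terms of the others is a step in the recent preprint \cite{Quadruples}.

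\subsection{The Lang--Vojta conjecture}
Our results prove new cases of the following conjecture; see \cite{VojtaBook}.

\begin{conjecture}[Lang--Vojta]\label{conj}
Let $X$ be a smooth projective variety over $\QQ$, and let $D$ be a normal crossings divisor such that $K_X+D$ is big. Then the $\ZZ$-points of a model of $X\setminus D$ are not Zariski dense.
\end{conjecture}

Indeed, let $X\subset(\PP^1)^{m+1}$ be the hypersurface defined by an irreducible polynomial $F$ which is unramified at the corner, and let $D$ be the union of the divisors $x_i=\infty$. If $n>C_m\delta$, then Corollary \ref{cor:factors} shows that the rational points of $X$ lying over $\ZZ^m$ are not dense. Assume now that $m\geq 2$, that $d_i\geq 2$, and that $F$ is general among the polynomials with given degrees and corner polynomial. Then $X$ is smooth and simply connected, $K_X+D$ is ample, and $D$ is a normal crossings divisor with only $m=\dim X$ components, which have a point in common.

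As far as we know, Conjecture \ref{conj} was open for such pairs, already for surfaces. Levin's form of Runge's method \cite{Levin} requires that no point lie on all boundary divisors. The method of Corvaja--Zannier \cite{CZ} requires more boundary divisors, on $X$ or on an unramified cover of $X\setminus D$, and the theorems of Faltings \cite{Faltings} and Vojta \cite{VojtaSemi} require a map to a semi-abelian variety. We refer to \cite{CGMP} for another recent approach.

We stress that our method, like Runge's, uses that $\ZZ$ has only one infinite place. It does not give the version of Conjecture \ref{conj} for $S$-integers of number fields. Also, our proof does not exhibit the exceptional hypersurface, and we do not expect $C_m$ to be optimal for $m\geq 3$.

\begin{con}
We let $\Qbar$ be the algebraic closure of $\QQ$ in $\CC$ and write $G_\QQ=\Gal(\Qbar/\QQ)$. If $v$ is a place of a number field $L$, then $|\cdot|_v$ extends the usual absolute value on $\QQ_v$, and $d_v=[L_v:\QQ_v]/[L:\QQ]$. The absolute value of a vector is the maximum of those of its coordinates, except that $|\nu|$ is the sum of the entries of a multi-index $\nu$. We write $\hgt$ for the absolute logarithmic height of a point of affine space. The height of a polynomial is that of its vector of coefficients.
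\end{con}

\section{Slowly growing algebraic numbers}

We will argue with sequences indexed by $\iota\in\mathbb{N}$, and we usually omit the index. To avoid passing to subsequences, we fix a non-principal ultrafilter on $\mathbb{N}$. A statement holds \emph{for almost all} $\iota$ if it holds on a member of this ultrafilter. Limits and the symbols $o(\cdot)$ and $O(\cdot)$ are taken along the ultrafilter. Note that a sequence with values in a finite set is constant for almost all $\iota$.

Let $\KK$ be the ring of sequences of algebraic numbers of bounded degree, where we identify sequences which agree for almost all $\iota$. This is an algebraically closed field containing $\Qbar$. A \emph{scale} is a sequence $h$ of positive real numbers tending to infinity. Given a scale $h$, the standard inequalities for heights show that
\[
K(h)=\{a\in\KK \ : \ \hgt(a)=o(h)\}
\]
is an algebraically closed subfield of $\KK$. By Liouville's inequality, if $a\in K(h)$ is non-zero, then
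\begin{equation}\label{eq:liouville}
|\sigma a|=\exp(o(h))\qquad\text{uniformly for }\sigma\in G_\QQ .
\end{equation}
A polynomial over $K(h)$ is represented by a sequence of polynomials of bounded degree. If it is irreducible over $K(h)$, then almost all of these are irreducible over $\Qbar$, because absolute irreducibility is a constructible condition on the coefficients.

We need the following well-known form of Eisenstein's theorem.

\begin{lemma}\label{lem:eisenstein}
Let $L$ be a number field. Let $\Phi=(\Phi_1,\ldots,\Phi_q)$ be polynomials over $L$ of degree at most $d$ in the variables $S=(S_1,\ldots,S_e)$ and $U=(U_1,\ldots,U_q)$. Let $(s,u)\in L^{e+q}$ be a zero of $\Phi$ at which $\partial\Phi/\partial U$ is invertible, and let $U=\sum_\nu c_\nu(S-s)^\nu$ be the formal solution of $\Phi=0$ with $c_0=u$. Then there are real numbers $a_v\geq 1$, indexed by the places of $L$, such that
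\[
|c_\nu|_v\leq a_v^{|\nu|+1}\qquad\text{and}\qquad \sum_v d_v\log a_v\leq C\big(1+\hgt(\Phi)+\hgt(s,u)\big),
\]
where $C$ depends only on $d$, $e$, and $q$.
\end{lemma}
\begin{proof}
We translate $(s,u)$ to the origin and multiply by the inverse of the Jacobian matrix. The system becomes $U=\Psi(S,U)$, where $\Psi$ and $\partial\Psi/\partial U$ vanish at the origin, and $\hgt(\Psi)$ is bounded by a constant times $1+\hgt(\Phi)+\hgt(s,u)$. By induction on $|\nu|\geq 1$, each coordinate of $c_\nu$ is a universal polynomial of degree at most $2|\nu|-1$ in the coefficients of $\Psi$, with non-negative integer coefficients. If we set all coefficients of $\Psi$ equal to one, the solution converges near the origin by the implicit function theorem. Thus, the sum of the coefficients of the universal polynomial grows at most exponentially in $|\nu|$. The lemma follows.
\end{proof}

\begin{definition}\label{def:approx}
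Let $h$ be a scale, let $e\geq 1$ be an integer, and let $\kappa\geq 1$ be a real number. An \emph{approximation of type $(e,\kappa)$ at scale $h$} is a pair $(s,y)\in\KK^e\times\KK$ with the following properties.
\begin{enumerate}
\item The point $s$ is a sequence in $\QQ^e$ with $|s|=O(\exp(-h))$, and its coordinates have a common denominator which is at most $\exp(\kappa h)$.
\item The coordinates of $s$ are algebraically independent over $K(h)$.
\item The element $y$ is integral over $K(h)[s]$.
\end{enumerate}
We let $Q(S,Y)\in K(h)[S,Y]$ be the minimal polynomial of $y$, and we let $N$ be its degree in $Y$. If $w\in K(h)$ is a root of $Q(0,Y)$ of multiplicity $N_w\geq 0$, we define the \emph{mass} of $w$ to be $\mu(w)=N_w/N$.
\end{definition}

As $Q$ is monic in $Y$, the masses add up to one. For almost all $\iota$, let $L$ be a number field of bounded degree containing $y$, the coefficients of $Q$, and the roots of $Q(0,Y)$. Hensel's lemma gives a factorization $Q=\prod_w Q_w$ in $L[[S]][Y]$, indexed by the distinct roots of $Q(0,Y)$, with $Q_w$ monic and $Q_w(0,Y)=(Y-w)^{N_w}$.

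\begin{lemma}\label{lem:hensel}
The following statements hold for almost all $\iota$.
\begin{enumerate}
\item There are $a_v\geq 1$ with $\sum_v d_v\log a_v=o(h)$ such that the coefficient of $S^\nu Y^l$ in $Q_w$, and in the remainder of $Y^i$ modulo $Q_w$ for $0\leq i<N$, is at most $a_v^{|\nu|+1}$ at $v$.
\item For every $\sigma\in G_\QQ$, the series $\sigma Q_w$ converges for $|S|\leq\exp(-h/2)$. For such $S$, all its roots lie in the disc with centre $\sigma w$ and radius $\exp(-h/(3N))$. For fixed $\sigma$, these discs are pairwise disjoint.
\end{enumerate}
\end{lemma}
\begin{proof}
The identity $Q=Q_w\cdot(Q/Q_w)$ is a system of equations for the coefficients of the two monic factors. Its Jacobian determinant at $S=0$ is, up to sign, the resultant of two coprime polynomials. Thus, Lemma \ref{lem:eisenstein} gives the bound for $Q_w$. The coefficients of the remainders are fixed polynomials in those of $Q_w$, so that $(1)$ follows after enlarging $a_v$.

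Since $L$ has bounded degree, we have $\log a_v=o(h)$ at every archimedean place. This gives the convergence. It also shows that $\sigma Q_w(S,Y)-(Y-\sigma w)^{N_w}$, expanded in powers of $Y-\sigma w$, has coefficients at most $\exp(-h/2+o(h))$. This locates the roots. The discs are disjoint by \eqref{eq:liouville}.
\end{proof}

As $s$ is rational, $\sigma y$ is a root of $(\sigma Q)(s,Y)$. It therefore lies in exactly one of the discs of Lemma \ref{lem:hensel}. We denote the corresponding root of $Q(0,Y)$ by $w(\sigma)$ and call it the \emph{label} of $\sigma$. Labels can be recognized as follows. Let $w'\in K(h)$ and $c>0$. Then, by \eqref{eq:liouville}, for almost all $\iota$ and all $\sigma$,
\begin{equation}\label{eq:label}
|\sigma y-\sigma w'|\leq\exp(-ch)\quad\Longrightarrow\quad w(\sigma)=w'.
\end{equation}

\section{Faltings's product theorem}

We now show that, for approximations at widely separated scales, the tuples of labels which occur have large total mass. We will use the product theorem in the following form.

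\begin{theorem}[Faltings]\label{thm:product}
Let $e_1,\ldots,e_r$ be positive integers and let $\epsilon>0$. There is a constant $C$ with the following property. Let $b_1,\ldots,b_r$ be positive integers with $b_j\geq Cb_{j+1}$ for $j<r$ and $b_r\geq C$. Let $R$ be a non-zero polynomial over $\QQ$ in $r$ blocks of variables $S_1,\ldots,S_r$ of sizes $e_1,\ldots,e_r$, of degree at most $b_j$ in $S_j$. Let $s_j\in\QQ^{e_j}$, and assume that $\partial^\nu R(s_1,\ldots,s_r)=0$ whenever $\sum_j|\nu_j|/b_j\leq\epsilon$. Then there are an index $j$ and a non-zero polynomial $T\in\QQ[S_j]$ such that
\[
T(s_j)=0,\qquad \deg T\leq C,\qquad b_j\hgt(T)\leq C\big(\hgt(R)+b_1+\ldots+b_r\big).
\]
\end{theorem}
\begin{proof}
For $r\geq 2$, see \cite[Theorems~3.1 and~3.3]{Faltings} and the explicit version in \cite[\S1]{Evertse}. There it is shown that the point lies on a product of subvarieties $Z_j\subset\PP^{e_j}$, at least one of them proper, such that the degree of $Z_j$ and that of its field of definition are bounded, and such that the height of $Z_j$ satisfies the above bound. We obtain $T$ from the Chow form of a proper $Z_j$ by taking the norm to $\QQ$. The case $r=1$ follows by adding one variable, with $b_2=1$, and giving it a value of sufficiently large height.
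\end{proof}

\begin{proposition}\label{prop:mass}
Let $h_1,\ldots,h_r$ be scales with $h_j=o(h_{j+1})$ for $j<r$. For each $j$, let $(s_j,y_j)$ be an approximation of type $(e_j,\kappa_j)$ at scale $h_j$, with masses $\mu_j$ and labels $w_j(\sigma)$. Define $e=\sum_j e_j$ and $\kappa=\sum_j\kappa_j$, and let
\[
\Sigma=\{(w_1(\sigma),\ldots,w_r(\sigma))\ :\ \sigma\in G_\QQ\}.
\]
Then, for almost all $\iota$,
\[
\mu(\Sigma):=\sum_{(w_1,\ldots,w_r)\in\Sigma}\mu_1(w_1)\cdots\mu_r(w_r)\ \geq\ \frac{e!}{\kappa^e\, e_1!\cdots e_r!}.
\]
\end{proposition}
\begin{proof}
We may and do assume that $\mu(\Sigma)$ is independent of $\iota$. Suppose that the inequality fails, and choose $A>\kappa$ such that
\[
\vartheta:=\mu(\Sigma)A^e\,e_1!\cdots e_r!/e!<1.
\]
Let $Q_j(S_j,Y_j)$ be the minimal polynomial of $y_j$, of degree $N_j$ in $Y_j$. Choose one number field $L$ of bounded degree which serves in Lemma \ref{lem:hensel} for all $j$.

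For each $\iota$, let $B$ be a real number which is sufficiently large in terms of $\iota$. In particular, quantities which depend only on $\iota$, or which are $O_\iota(\log B)$, are $o(B)$. Define $D_j=\lfloor B/h_j\rfloor$, and note that $D_j=o(B)$. The \emph{weight} of a multi-index $\nu=(\nu_1,\ldots,\nu_r)$ is $\sum_j h_j|\nu_j|$.

\medskip
\emph{Step 1: the auxiliary polynomial.} We look for a non-zero $P$ in $L[S_1,\ldots,S_r,Y_1,\ldots,Y_r]$ of degree at most $D_j$ in $S_j$ and of degree less than $N_j$ in $Y_j$. For $w\in\Sigma$, let $P_w$ be the remainder of $P$ modulo $Q_{1,w_1},\ldots,Q_{r,w_r}$. We require that no $P_w$ contain a monomial $S^\nu Y^l$ with $\nu$ of weight at most $AB$.

As $B\to\infty$, the number of unknowns and the number of linear equations are asymptotic to
\[
\prod_{j}\frac{N_jD_j^{e_j}}{e_j!}\qquad\text{and}\qquad \mu(\Sigma)\,\frac{A^e}{e!}\prod_j N_jD_j^{e_j},
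\]
respectively. Thus, the ratio of equations to unknowns tends to $\vartheta<1$. By Lemma \ref{lem:hensel}, the height of the system is at most $\sum_j(AB/h_j+1)\,o(h_j)=o(B)$. By Siegel's lemma over $L$ (see \cite[\S2.9]{BG}), there is a solution $P\neq 0$ with $\hgt(P)=o(B)$.

\medskip
\emph{Step 2: vanishing at the point.} Since the coordinates of $s_j$ are algebraically independent over $K(h_j)$, the number $y_j$ is a simple root of $Q_j(s_j,Y_j)$. Let $\eta_j\in L[[S_j-s_j]]$ be the root of $Q_j$ with $\eta_j(s_j)=y_j$. As $\hgt(s_j,y_j)=O(h_j)$, Lemma \ref{lem:eisenstein} bounds the coefficients of $\eta_j$ by $c_{j,v}^{|\nu_j|+1}$, where $c_{j,v}\geq 1$ and $\sum_v d_v\log c_{j,v}=O(h_j)$. Write
\[
\phi=P(S,\eta_1,\ldots,\eta_r)=\sum_\nu\phi_\nu(S-s)^\nu .
\]
Let $\epsilon>0$, and let $\nu$ have weight at most $\epsilon B$. Below, $C'$ denotes a large constant which is independent of $\iota$, $B$, and $\epsilon$.

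At a finite place $v$, we have
\[
|\phi_\nu|_v\leq|P|_v\prod_j\max(1,|s_j|_v)^{D_j}\,c_{j,v}^{|\nu_j|+N_j}.
\]
By the assumption on the denominators of the $s_j$, it follows that
\begin{equation}\label{eq:finite}
\sum_{v\nmid\infty}d_v\log|\phi_\nu|_v\leq(\kappa+C'\epsilon+o(1))B.
\end{equation}

Now, let $\sigma\in G_\QQ$ and let $w=(w_j(\sigma))_j\in\Sigma$. Consider the polydisc $|S_j-s_j|\leq\exp(-C'h_j)$. On this polydisc $\sigma\eta_j$ converges and is a root of $\sigma Q_j$. Its value at the centre lies in the disc of Lemma \ref{lem:hensel} around $\sigma w_j$. By continuity, all its values do, so that $\sigma\eta_j$ is a root of $\sigma Q_{j,w_j}$. Therefore
\[
\sigma\phi=(\sigma P_w)(S,\sigma\eta_1,\ldots,\sigma\eta_r)
\]
on the polydisc. Here $|S_j|=O(\exp(-h_j))$, and only monomials of weight greater than $AB$ occur. By Lemma \ref{lem:hensel}, a term of weight $\omega$ has size at most $\exp(o(B)-(1-o(1))\omega)$. Summing these terms, we find that $|\sigma\phi|\leq\exp(-AB+o(B))$. Cauchy's inequality gives
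\begin{equation}\label{eq:infinite}
\log|\sigma\phi_\nu|\leq(-A+C'\epsilon+o(1))B .
\end{equation}

We fix $\epsilon$ with $2C'\epsilon<A-\kappa$. Then \eqref{eq:finite}, \eqref{eq:infinite}, and the product formula show that, for almost all $\iota$, we have $\phi_\nu=0$ for every $\nu$ of weight at most $\epsilon B$.

\medskip
\emph{Step 3: the contradiction.} The $Q_j$ are absolutely irreducible and involve disjoint sets of variables. Thus, the ring $\mathcal{A}=L[S,Y]/(Q_1,\ldots,Q_r)$ is a domain. It is free over $\QQ[S]$ of rank $N=[L:\QQ]N_1\cdots N_r$, which we may assume to be independent of $\iota$. The class of $P$ in $\mathcal{A}$ is non-zero, so that its norm $R\in\QQ[S]$ is non-zero. The degree of $R$ in $S_j$ is at most $b_j:=2ND_j$, and
\[
\hgt(R)\leq N\hgt(P)+O_\iota(\log B)=o(B).
\]
Since $P$ divides $R$ in $\mathcal{A}$, the series $\phi$ divides $R$ in $L[[S-s]]$. By Step 2, we have $\partial^\nu R(s)=0$ whenever $\sum_j|\nu_j|/b_j\leq\epsilon/(2N)$.

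As $b_j/b_{j+1}\sim h_{j+1}/h_j$ tends to infinity, Theorem \ref{thm:product} applies for almost all $\iota$. It gives an index $j$, which we may take independent of $\iota$, and a non-zero polynomial over $\QQ$ of bounded degree and of height $o(B)/b_j=o(h_j)$ which vanishes at $s_j$. Hence, the coordinates of $s_j$ are algebraically dependent over $K(h_j)$, contrary to Definition \ref{def:approx}.
\end{proof}

\section{Galois covers}

From now on we use the coordinates $t_i=1/x_i$, so that the corner becomes the origin. Let $U\subset\Aff^m_\QQ$ be an open neighbourhood of the origin, and let $\widetilde U\to U$ be a connected finite \'etale Galois cover with group $\Gamma$, acting on the right.

Choose a regular function $z$ near the fibre over the origin which separates the geometric points of this fibre. After multiplying $z$ by a polynomial which does not vanish at the origin, it is integral over $\QQ[t]$. Thus, shrinking $U$, we may assume that $\widetilde U$ is given by an equation $G(t,z)=0$, where $G\in\QQ[t,z]$ is irreducible and monic in $z$.

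Fix a closed polydisc $\DD\subset U(\CC)$ around the origin and a holomorphic section $p$ of the cover near $\DD$. The roots of $G$ are the holomorphic functions $\theta_g(t)=z(p(t)g)$, where $g\in\Gamma$. For every $\tau\in\DD\cap\QQ^m$, there is a homomorphism $\rho_\tau:G_\QQ\to\Gamma$ such that
\begin{equation}\label{eq:rho}
\sigma(\theta_g(\tau))=\theta_{\rho_\tau(\sigma)g}(\tau).
\end{equation}
We define $\Pi_\tau=\rho_0(G_\QQ)\rho_\tau(G_\QQ)\subset\Gamma$.

\begin{theorem}\label{thm:cover}
The points $\tau=(1/x_1,\ldots,1/x_m)\in\DD$ with $x_i\in\ZZ$ and $|\Pi_\tau|<|\Gamma|/C_m$ are not Zariski dense in $\Aff^m$.
\end{theorem}

Call a sequence of points $\tau=(1/x_1,\ldots,1/x_m)\in\DD$ with $x_i\in\ZZ$ \emph{generic} if every non-zero polynomial over $\QQ$ vanishes at only finitely many of its terms. Every dense set of such points contains a generic sequence. We therefore fix a generic sequence $\tau$, we let $\Pi$ be the value of $\Pi_\tau$ for almost all $\iota$, and we have to show that $|\Pi|\geq|\Gamma|/C_m$. Note that $|x_i|\to\infty$, and that the coordinates of $\tau$ are algebraically independent over $\QQ$ as elements of $\KK$.

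\subsection{The blocks}
Partition $\{1,\ldots,m\}$ into blocks $I_1,\ldots,I_r$ as follows: the ratio $\log|x_i|/\log|x_{i'}|$ has a finite non-zero limit if $i$ and $i'$ lie in the same block, and tends to zero if $i$ lies in an earlier block than $i'$. Fix $\epsilon>0$. We can choose scales $h_1,\ldots,h_r$ and positive integers $k_1,\ldots,k_m$, the latter independent of $\iota$, such that
\begin{equation}\label{eq:ki}
h_j\leq k_i\log|x_i|\leq(1+\epsilon)h_j\qquad(i\in I_j).
\end{equation}
Then $h_j=o(h_{j+1})$. Write $K_j=K(h_j)$ and $\tau^{(j)}=(1/x_i)_{i\in I_j}$. Let $\tau^{[j]}\in\DD$ be the point obtained from $\tau$ by replacing the coordinates in $I_{j+1},\ldots,I_r$ by zero. Thus $\tau^{[0]}=0$ and $\tau^{[r]}=\tau$. The coordinates of $\tau^{[j-1]}$ lie in $K_j$. Therefore
\[
q_{j,g}=\big(0,\theta_g(\tau^{[j-1]})\big)\qquad(g\in\Gamma)
\]
are distinct $K_j$-points of $\Aff^{I_j}\times\Aff^1$.

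We attach an approximation to each block. Let $W_j\subset\Aff^{I_j}\times\Aff^1$ be the Zariski closure over $K_j$ of the point $(\tau^{(j)},\theta_1(\tau^{[j]}))$, and let $e_j=\dim W_j$. As the coordinates of $\tau^{(j)}$ do not lie in $K_j$, we have $1\leq e_j\leq|I_j|$. Since $G$ is monic, the map $u=(t_i^{k_i})_{i\in I_j}$ is finite on $W_j$. Let $V_j=u(W_j)$.

The cone of $V_j$ at infinity and its tangent cone at the origin have dimension at most $e_j$. Choose a linear map $\Lambda_j:\Aff^{I_j}\to\Aff^{e_j}$ with integer coefficients whose kernel contains no non-zero vector of either cone. Then $\Lambda_j\circ u:W_j\to\Aff^{e_j}$ is finite and surjective. Next, choose a linear form $\ell_j$ on $\Aff^{I_j}\times\Aff^1$ with integer coefficients such that
\begin{enumerate}
\item $\ell_j$ generates the function field of $W_j$ over that of $\Aff^{e_j}$;
\item $\ell_j$ is injective on the finite set consisting of the points $q_{j,g}$ and the points of $W_j$ over $0\in\Aff^{e_j}$.
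\end{enumerate}
Both choices are possible, since the conditions hold on a dense open set over $K_j$. Define
\[
s_j=\Lambda_j(u(\tau^{(j)})),\qquad y_j=\ell_j\big(\tau^{(j)},\theta_1(\tau^{[j]})\big).
\]
By \eqref{eq:ki}, the pair $(s_j,y_j)$ is an approximation of type $(e_j,(1+\epsilon)|I_j|)$ at scale $h_j$. For $J\subset\Gamma$, we write $\mu_j(J)$ for the sum of the masses of the numbers $\ell_j(q_{j,g})$ with $g\in J$. Note that $\mu_j(\Gamma)\leq 1$. Finally, with $e=\sum_je_j$, define
\[
c_\epsilon=\frac{e!}{((1+\epsilon)m)^e\,e_1!\cdots e_r!}\ \geq\ ((1+\epsilon)m)^{-m}.
\]

\begin{lemma}\label{lem:lower}
There is an element $\gamma\in\Gamma$ such that $\mu_r(\gamma^{-1}\Pi)\geq c_\epsilon$.
\end{lemma}
\begin{proof}
Let $\sigma\in G_\QQ$. Write $\rho_j=\rho_{\tau^{[j]}}(\sigma)$ and $g_j=\rho_{j-1}^{-1}\rho_j$. By \eqref{eq:rho},
\[
\sigma\big(\theta_1(\tau^{[j]})\big)=\theta_{\rho_j}(\tau^{[j]})\qquad\text{and}\qquad \sigma\big(\theta_{g_j}(\tau^{[j-1]})\big)=\theta_{\rho_j}(\tau^{[j-1]}).
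\]
These two numbers differ by $O(|\tau^{(j)}|)$, uniformly in $\sigma$. By \eqref{eq:label}, the $j$-th label of $\sigma$ is $\ell_j(q_{j,g_j})$. On the other hand, the product telescopes:
\[
g_1g_2\cdots g_r=\rho_0^{-1}\rho_r\in\Pi .
\]
Thus, Proposition \ref{prop:mass} gives
\[
c_\epsilon\leq\sum_{g_1,\ldots,g_{r-1}\in\Gamma}\mu_1(g_1)\cdots\mu_{r-1}(g_{r-1})\,\mu_r\big((g_1\cdots g_{r-1})^{-1}\Pi\big)\leq\max_{\gamma\in\Gamma}\mu_r(\gamma^{-1}\Pi).\qedhere
\]
\end{proof}

\subsection{The last block}
Write $t=(t',t'')$ and $\tau=(\tau',\tau'')$, where $t''$ consists of the $k:=|I_r|$ coordinates in the last block. Let $E$ be the algebraic closure of $\QQ(t')$ in the function field of $\widetilde U$, and let $H\subset\Gamma$ be the subgroup which fixes $E$. Then $H$ is normal and $\Gamma/H=\Gal(E/\QQ(t'))$.

Let $K'\subset K_r$ be the algebraic closure of $\QQ(\tau')$, and let $X'$ be the Zariski closure over $K'$ of the point $(\tau'',\theta_1(\tau))$. As $\tau$ is generic, $X'$ is an irreducible component of the hypersurface $G(\tau',t'',z)=0$ and has degree $|H|$ over $\Aff^k$. Its points over $t''=0$ are the $q_{r,g}$ with $g$ in a single coset of $H$. Since $W_r\subset X'_{K_r}$, the measure $\mu_r$ is supported on this coset.

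The variety $W_r$ may be much smaller than $X'_{K_r}$. Nevertheless, its mass cannot concentrate on a small part of the coset.

\begin{lemma}\label{lem:upper}
If $J$ is a subset of this coset, then $\mu_r(J)\leq(|J|/|H|)^{1/k}$.
\end{lemma}
\begin{proof}
We may assume that $J$ is non-empty. Let $0<A<(|H|/|J|)^{1/k}$, and let $M$ be large. Give $t_i$ the weight $1/k_i$. The monomials $(t'')^\nu z^l$, with $(t'')^\nu$ of weight at most $M$ and $l<|H|$, are linearly independent on $X'$. Their number is asymptotic to $c|H|M^k$ for some $c>0$. The $t_i$ with $i\in I_r$ are local coordinates on $X'$ at each $q_{r,g}$ with $g\in J$. Asking that the expansions at these points have no terms of weight at most $AM$ imposes asymptotically $c|J|(AM)^k$ linear conditions. Hence, some non-zero $K'$-linear combination $f$ of our monomials satisfies them. As $W_r$ contains a generic point of $X'$ over $K'$, the function $f$ is not identically zero on $W_r$.

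Let $N$ be the degree of $W_r\to\Aff^{e_r}$. Restricting the norm of $f$ to a general line through the origin, with parameter $\lambda$, we obtain a non-zero polynomial in $\lambda$. It is the product of the values of $f$ on the $N$ branches of $W_r$ over this line. We expand these branches in Puiseux series at $\lambda=\infty$ and at $\lambda=0$.

At $\lambda=\infty$, we have $u=O(\lambda)$ on every branch. Indeed, otherwise the leading coefficient of $u$ would lie in $\ker\Lambda_r$ and in the cone of $V_r$ at infinity. Thus $t_i=O(\lambda^{1/k_i})$. It follows that our polynomial has degree at most $N(M+c')$, where $c'$ accounts for the powers of $z$ and does not depend on $M$.

At $\lambda=0$, all branches are bounded. By the choice of $\ell_r$, exactly $N\mu_r(J)$ of them tend to a point $q_{r,g}$ with $g\in J$. On such a branch $u$ tends to zero, and the same argument with the tangent cone gives $u=O(\lambda)$. Hence $f=O(\lambda^{AM})$ on this branch. Our polynomial therefore vanishes to order at least $N\mu_r(J)AM$ at zero.

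We conclude that $\mu_r(J)AM\leq M+c'$. Now let $M$ tend to infinity, and then let $A$ tend to $(|H|/|J|)^{1/k}$.
\end{proof}

Let $\overline\Pi$ be the image of $\Pi$ in $\Gamma/H$. Since $\Pi$ is a double coset and $H$ is normal, all fibres of $\Pi\to\overline\Pi$ have the same cardinality, say $\beta|H|$. Thus
\begin{equation}\label{eq:fibres}
\frac{|\Pi|}{|\Gamma|}=\beta\cdot\frac{|\overline\Pi|}{|\Gamma/H|}.
\end{equation}
The set $\gamma^{-1}\Pi$ of Lemma \ref{lem:lower} meets any coset of $H$ in at most $\beta|H|$ elements. Therefore, Lemmas \ref{lem:lower} and \ref{lem:upper} give
\begin{equation}\label{eq:beta}
\beta\geq c_\epsilon^{\,k}.
\end{equation}

For two variables of comparable size, Runge's original argument gives a better bound.

\begin{lemma}\label{lem:runge}
If $m=2$ and $r=1$, then $\beta\geq 1/2$.
\end{lemma}
\begin{proof}
Here $K'=\Qbar$, and $X'$ contains the graph of $\theta_g$ if and only if $g\in H$. Let $J=\Pi\cap H$, so that $|J|=\beta|H|$. Suppose that $\beta<1/2$, and choose $A>2$ with $\beta A^2<2$. Give $t_i$ the weight $\alpha_i=\lim\log|x_i|/h_1$, and let $M$ be large.

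Consider polynomials $f\in\Qbar[t_1,t_2,z]$ of degree at most $M/\alpha_i$ in $t_i$ and of degree less than $|H|$ in $z$. They form a space of dimension asymptotic to $|H|M^2/(\alpha_1\alpha_2)$. Asking that $f(t,\theta_g(t))$ have no terms of weight at most $AM$, for all $g\in J$, imposes asymptotically $|J|A^2M^2/(2\alpha_1\alpha_2)$ conditions. Fix a non-zero solution $f$. As $\tau$ is generic, $\xi=f(\tau,\theta_1(\tau))$ is non-zero for almost all $\iota$.

Let $\sigma\in G_\QQ$ and $g=\rho_0(\sigma)^{-1}\rho_\tau(\sigma)$. By \eqref{eq:rho}, applying $\sigma$ to the Taylor coefficients of $\theta_g$ gives $\theta_{\rho_\tau(\sigma)}$. The graph of the latter function passes through $(\tau,\sigma(\theta_1(\tau)))$, and so lies on $\sigma X'$. Hence $g\in J$, and $\sigma\xi$ is the value at $\tau$ of a conjugate of the series $f(t,\theta_g(t))$. It follows that $|\sigma\xi|\leq\exp(-(AM-o(1))h_1)$ for all $\sigma$.

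On the other hand, $\xi$ becomes an algebraic integer after multiplication by a positive integer of size at most $\exp((2M+c'+o(1))h_1)$, with $c'$ independent of $M$. If $M$ is large enough, we obtain a non-zero algebraic integer all of whose conjugates have absolute value less than one. This is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
We use induction on $m$. We include the case $m=0$, with $C_0=1$, where the statement holds because $\rho_0$ is surjective for a connected cover of a point.

Let $m\geq 1$. The cover $\widetilde U/H\to U$ has function field $E(t'')$. Near the origin, it is therefore the pull-back of a connected \'etale Galois cover of a neighbourhood of the origin in $\Aff^{m-k}$, with group $\Gamma/H$. For this cover and the section induced by $p$, the set attached to $\tau'$ is $\overline\Pi$. Since $\tau'$ is generic, the induction hypothesis gives $|\overline\Pi|\geq|\Gamma/H|/C_{m-k}$. By \eqref{eq:fibres}, it suffices to show that $\beta\geq C_{m-k}/C_m$.

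Letting $\epsilon$ tend to zero in \eqref{eq:beta}, we get $\beta\geq m^{-mk}$. As $C_{m-k}\leq m^{m(m-k)}$, this is enough if $m\neq 2$. If $m=2$, then $C_{m-k}=1$ and we need $\beta\geq 1/2$. For $r=1$, this is Lemma \ref{lem:runge}. For $r=2$, we have $k=e_1=e_2=1$, so that $c_\epsilon=1/(2(1+\epsilon)^2)$, and it follows from \eqref{eq:beta}.
\end{proof}

\section{Polynomials}

We now deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The polynomial $F^*(t,z)=t_1^{d_1}\cdots t_m^{d_m}F(1/t_1,\ldots,1/t_m,z)$ satisfies $F^*(0,z)=F_\infty(z)$. Thus, the open set $U$ on which $F^*$ has $n$ distinct roots contains the origin. The orderings of these roots form an \'etale $S_n$-torsor over $U$. An ordering of the roots of $F_\infty$ extends to a holomorphic section $p$ near a small polydisc $\DD$. Let $\widetilde U$ be the connected component over $\QQ$ which contains this section. It is a Galois cover with group $\Gamma$, and we have $\rho_0(G_\QQ)=\Gamma_\infty$ and $\rho_\tau(G_\QQ)=\Gamma_x$ for $\tau=(1/x_i)_i\in\DD$. The integer points which do not give a point of $\DD$ lie on finitely many hyperplanes. The result now follows from Theorem \ref{thm:cover}.
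\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Since $\Gamma_\infty$ is trivial and $C_2=2$, the first statement is a special case of Theorem \ref{thm:main}. If $F(x,z)$ has a rational root, then $\Gamma_x$ fixes a root. As $\Gamma$ is transitive, the index of $\Gamma_x$ is then at least $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:factors}]
Let $x$ lie outside the hypersurface of Theorem \ref{thm:main}. Let $O$ be an orbit of $\Gamma_x$ on the roots, and let $i\in O$. Every element of $\Gamma_\infty\Gamma_x$ sends $i$ into the set $\Gamma_\infty O$, which has at most $\delta|O|$ elements. As $\Gamma$ is transitive, we get $|\Gamma_\infty\Gamma_x|\leq\delta|O||\Gamma|/n$. This proves $(1)$.

In the situation of $(2)$, the index of $\Gamma_x$ is at most $C_m<n$. The group $\Gamma$ is transitive on the subsets of any given size, so that a subgroup with an orbit of size $0<l<n$ has index at least $\binom{n}{l}\geq n$. Thus $\Gamma_x$ is transitive.
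\end{proof}

\begin{remark}\label{rem:sharp}
The constant in Theorem \ref{thm:main} cannot be smaller than $2^{m-1}$. To see this, let $m\geq 2$, and let $F$ be the irreducible polynomial satisfied by
\[
z=\sum_{i=2}^m2^i\sqrt{(1-x_1^{-2})(1-x_i^{-2})}.
\]
It is split at the corner, and $\Gamma=(\ZZ/2\ZZ)^{m-1}$. The set $\mathcal{P}$ of integers $a>1$ such that $a^2-1$ is three times a square is infinite. Thus $\mathcal{P}^m$ is Zariski dense, and $\Gamma_x$ is trivial for every $x\in\mathcal{P}^m$. In particular, both assertions of Theorem \ref{thm:plane} are optimal.
\end{remark}

\begin{thebibliography}{CGMP26}

\bibitem[AMZ21]{AMZ1}
F.~Amoroso, D.~Masser, and U.~Zannier.
\newblock Pencils of norm form equations and a conjecture of Thomas.
\newblock \emph{Mathematika}, 67:897--916, 2021.

\bibitem[AMZ26]{AMZ2}
F.~Amoroso, D.~Masser, and U.~Zannier.
\newblock Pencils of norm form equations and a conjecture of Thomas, II.
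\newblock arXiv:2609.09995.

\bibitem[BG06]{BG}
E.~Bombieri and W.~Gubler.
\newblock \emph{Heights in Diophantine geometry}.
\newblock Cambridge University Press, 2006.

\bibitem[Bom82]{BombieriThue}
E.~Bombieri.
\newblock On the Thue--Siegel--Dyson theorem.
\newblock \emph{Acta Math.}, 148:255--296, 1982.

\bibitem[Bom83]{BombieriWeil}
E.~Bombieri.
\newblock On Weil's ``th\'eor\`eme de d\'ecomposition''.
\newblock \emph{Amer. J. Math.}, 105:295--308, 1983.

\bibitem[BPV96]{BPV}
E.~Bombieri, A.~J. van~der Poorten, and J.~D. Vaaler.
\newblock Effective measures of irrationality for cubic extensions of number fields.
\newblock \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 23:211--248, 1996.

\bibitem[BPW26]{BPW}
D.~Bonolis, L.~B. Pierce, and K.~Woo.
\newblock Counting points in thin sets: a survey.
\newblock arXiv:2603.23334.

\bibitem[CGMP26]{CGMP}
R.~C. Chen, N.~Garcia-Fritz, S.~Mathur, and H.~Pasten.
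\newblock Towards Lang--Vojta via degeneration.
\newblock arXiv:2602.06956.

\bibitem[Chu83]{Chudnovsky}
G.~V. Chudnovsky.
\newblock The Thue--Siegel--Roth--Schmidt theorem for values of algebraic functions.
\newblock \emph{Proc. Japan Acad. Ser. A}, 59:281--284, 1983.

\bibitem[CZ04]{CZ}
P.~Corvaja and U.~Zannier.
\newblock On integral points on surfaces.
\newblock \emph{Ann. of Math. (2)}, 160:705--726, 2004.

\bibitem[D\`eb86]{Debes}
P.~D\`ebes.
\newblock $G$-fonctions et th\'eor\`eme d'irr\'eductibilit\'e de Hilbert.
\newblock \emph{Acta Arith.}, 47:371--402, 1986.

\bibitem[Eve95]{Evertse}
J.-H. Evertse.
\newblock An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma.
\newblock \emph{Acta Arith.}, 73:215--248, 1995.

\bibitem[Fal91]{Faltings}
G.~Faltings.
\newblock Diophantine approximation on abelian varieties.
\newblock \emph{Ann. of Math. (2)}, 133:549--576, 1991.

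\bibitem[FW94]{FW}
G.~Faltings and G.~W\"ustholz.
\newblock Diophantine approximations on projective spaces.
\newblock \emph{Invent. Math.}, 116:109--138, 1994.

\bibitem[Lev08]{Levin}
A.~Levin.
\newblock Variations on a theme of Runge: effective determination of integral points on certain varieties.
\newblock \emph{J. Th\'eor. Nombres Bordeaux}, 20:385--417, 2008.

\bibitem[Reg26]{Quadruples}
The regularity of Diophantine quadruples via arithmetic tensor geometry.
\newblock Preprint, arXiv:2612.31374.

\bibitem[Run87]{Runge}
C.~Runge.
\newblock Ueber ganzzahlige L\"osungen von Gleichungen zwischen zwei Ver\"anderlichen.
\newblock \emph{J. Reine Angew. Math.}, 100:425--435, 1887.

\bibitem[Ser97]{Serre}
J.-P. Serre.
\newblock \emph{Lectures on the Mordell--Weil theorem}.
\newblock Vieweg, third edition, 1997.

\bibitem[Spr83]{Sprindzuk}
V.~G. Sprind\v{z}uk.
\newblock Arithmetic specializations in polynomials.
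\newblock \emph{J. Reine Angew. Math.}, 340:26--52, 1983.

\bibitem[Voj87]{VojtaBook}
P.~Vojta.
\newblock \emph{Diophantine approximations and value distribution theory}.
\newblock Lecture Notes in Mathematics 1239. Springer, 1987.

\bibitem[Voj96a]{VojtaSemi}
P.~Vojta.
\newblock Integral points on subvarieties of semiabelian varieties, I.
\newblock \emph{Invent. Math.}, 126:133--181, 1996.

\bibitem[Voj96b]{VojtaMoving}
P.~Vojta.
\newblock Roth's theorem with moving targets.
\newblock \emph{Amer. J. Math.}, 118:989--996, 1996.

\end{thebibliography}

\end{document}
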